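\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\sph}{\mathbb S^{n-1}}
\newcommand{\HH}{\mathcal H^{n-1}}
\newcommand{\MM}{\mathcal M}
\newcommand{\dif}{\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Equality in Macbeath's Inequality]{Rigidity of Maximal Inscribed Polytopes and the Equality Case of Macbeath's Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the convex bodies in $\R^n$ that are worst approximated in volume by inscribed polytopes with $m$ vertices, for all $n\geq2$ and $m\geq n+1$. Macbeath proved in 1951 that ellipsoids are extremal. We show that they are the only extremal bodies and even the only local extremizers, and that the deficit in Macbeath's inequality controls the square of the distance from the class of ellipsoids.

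The proof turns stationarity into constancy along linear reflection shadow systems. The first variation produces a measure on the maximal polytopes whose vertex normals reproduce the surface measure of the body. Convexity then shows that reversing all chords of a given direction carries each such measure to another one. This yields a field of normal vectors that can exist only on a quadric.
\end{abstract}

\section{Introduction}

The approximation of convex bodies by polytopes is one of the oldest sources of affine extremal problems; see \cite{FejesToth,Gruber,Schneider}. Ellipsoids are typically the bodies that are hardest to approximate, and Steiner symmetrization is the standard way to prove it. When the functional is an average, as for the expected volume of a random polytope \cite{Groemer74}, symmetrization also shows that no other body is extremal.

This paper concerns the corresponding question for best approximation. For a convex body $K\subset\R^n$ and $m\geq n+1$, let
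\[
M_m(K):=\max\{\vol_n(\conv\{v_1,\dots,v_m\}):v_1,\dots,v_m\in K\}.
\]
Macbeath \cite{Macbeath} proved the affine inequality
\begin{equation}\label{eq:Mac}
\frac{M_m(K)}{\vol_n(K)}\geq\alpha_{n,m}:=\frac{M_m(B_2^n)}{\vol_n(B_2^n)}.
\end{equation}
The case of triangles and tetrahedra goes back to Blaschke \cite{Blaschke}; see also McKinney \cite{McKinney} for simplices in symmetric bodies. In the plane, Sas \cite{Sas} proved \eqref{eq:Mac} for every $m$, and there equality characterizes ellipses. His proof rotates the regular $m$-gon. For $n\geq3$ the maximal polytopes of the ball are unknown for all but a few $m$, and Macbeath's argument does not identify the cases of equality. We know of no published proof of uniqueness that covers all $n$ and $m$, and of no such result on local minimizers or stability. We settle all three questions. Local minimizers are understood with respect to the Hausdorff metric.

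\begin{thm}\label{thm:main}
Let $n\geq2$ and $m\geq n+1$. For a convex body $K\subset\R^n$, the following are equivalent:
\begin{enumerate}
\item[(i)] equality holds in \eqref{eq:Mac};
\item[(ii)] $K$ is a local minimizer of $M_m/\vol_n$;
\item[(iii)] $K$ is an ellipsoid.
\end{enumerate}
\end{thm}

Let $A(K)$ be the infimum of $\vol_n(K\triangle E)/\vol_n(K)$ over all ellipsoids $E$ with the volume of $K$.

\begin{thm}\label{thm:stab}
For $n\geq2$ and $m\geq n+1$ there is $c_{n,m}>0$ such that every convex body $K\subset\R^n$ satisfies
\[
\frac{M_m(K)}{\vol_n(K)}\geq\alpha_{n,m}\bigl(1+c_{n,m}A(K)^2\bigr).
\]
\end{thm}

The constant is obtained by compactness and is not explicit. For $n=2$ the exponent $2$ cannot be lowered; see Remark~\ref{rem:sharp}. The method also applies to the intrinsic volumes $V_j$ and to symmetric polytopes.

\begin{thm}\label{thm:var}
Let $n\geq2$.
\begin{enumerate}
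\item[(a)] If $1\leq j\leq n-1$ and $m\geq j+1$, then Euclidean balls are the only local minimizers of
\[
K\longmapsto\vol_n(K)^{-j/n}\max_{v_i\in K}V_j(\conv\{v_1,\dots,v_m\}).
\]
\item[(b)] If $m\geq n$, then among origin-symmetric convex bodies, ellipsoids are the only local minimizers of
\[
K\longmapsto\vol_n(K)^{-1}\max_{v_i\in K}\vol_n(\conv\{\pm v_1,\dots,\pm v_m\}).
\]
\end{enumerate}
\end{thm}

Our starting point is the idea used by Lin and Xing \cite{LinXing} for the fixed points of $\Gamma_p\Pi_p^\ast$. They write their functional as an average over a family of simpler quantities, each having a convexity property along the linear reflection shadow system $(K_t)$. If the average is stationary at $t=1$, almost every member of the family must be constant on $[-1,1]$. The variational use of continuous Steiner symmetrization for fixed-point problems comes from Milman, Shabelman and Yehudayoff \cite{MSY}, and was applied to $\Gamma_p\Pi_p^\ast$ independently by Dai and Wang \cite{DaiWang}. Earlier results on local extremizers by shadow systems include \cite{MeyerReisner,MY}.

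Two obstacles arise for $M_m$. First, it is a maximum and not an average, so no measure is given in advance. Second, a polytope touches $K$ only at its vertices, so its behavior along $(K_t)$ concerns just $m$ chords. The usual conclusion, that the midpoints of all chords parallel to a direction lie in a hyperplane, is therefore not directly available.

Section~\ref{sec:pre} collects the facts we need on shadow systems and generalized gradients. In Section~\ref{sec:bal} we remove the first obstacle: at a local minimizer, the first variation supplies a measure on the maximal polytopes, which we call a \emph{balancing measure}. In Section~\ref{sec:const} we show that almost every polytope stays maximal along the whole shadow system. Consequently, reversing the chords of $K$ in a generic direction maps balancing measures to balancing measures. In Section~\ref{sec:rig} we use this invariance to construct an outer normal field $N$ on $\partial K$ with
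\[
\ip{N(x)}{x-y}=\ip{N(y)}{y-x},
\]
and we deduce that $K$ is an ellipsoid. Section~\ref{sec:stab} combines uniqueness with a second-order analysis at the ball to prove Theorem~\ref{thm:stab}.

Some of the other ingredients have precedents. Balancing measures are analogous to the eutaxy conditions of lattice packing and covering; compare Kallus \cite{Kallus}. The identity for $N$ is the one behind the Joachimsthal integral of billiards in a quadric. Arnold and Tabachnikov \cite{AT} showed that it characterizes quadrics among smooth hypersurfaces, and we prove the measurable version needed here. Averaging over rotated copies of an optimal polytope goes back to Sas \cite{Sas} and Schneider \cite{Schneider67}. Section~\ref{sec:stab} follows the general pattern of Fuglede \cite{Fuglede} and Bianchi and Egnell \cite{BE}.

\section{Notation and Preliminaries}\label{sec:pre}

We refer to \cite{Schneider} for the theory of convex bodies and to \cite{Clarke} for generalized gradients.

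\subsection{Convex bodies}
We write $\mathcal K_o^n$ for the convex bodies containing the origin $o$ in their interiors. Null sets in $\partial K$ are taken with respect to $\HH$. Almost every $x\in\partial K$ is \emph{regular}, that is, it has a unique outer unit normal $\nu(x)$, and
\begin{equation}\label{eq:vol}
\int_{\partial K}\ip{x}{\nu(x)}\,\dif\HH(x)=n\vol_n(K).
\end{equation}

\subsection{Shadow systems}
Let $u\in\sph$, and let $R_u$ be the reflection in $u^\perp$. For $x\in K$, let $F_u(x)$ be the $u$-coordinate of the midpoint of the chord $K\cap(x+\R u)$. Put
\[
x(t):=x+(t-1)F_u(x)u,\qquad K_t:=\{x(t):x\in K\},\qquad -1\leq t\leq1.
\]
This is the linear reflection shadow system of $K$. Each $K_t$ is a convex body with the volume of $K$. Moreover, $K_1=K$, $K_{-t}=R_uK_t$, and $K_0$ is the Steiner symmetral of $K$. The map
\[
\iota_u(x):=R_u\,x(-1)
\]
reverses every chord of $K$ parallel to $u$, and it restricts to a Borel involution of $\partial K$. We call $u$ \emph{generic} if $\ip{\nu(x)}{u}\neq0$ for almost every $x\in\partial K$. By Fubini's theorem, almost every $u$ is generic.

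\begin{lem}\label{lem:iota}
If $u$ is generic, then $\iota_u$ preserves the measure $|\ip{\nu}{u}|\,\dif\HH$ on $\partial K$, and hence preserves null sets. Furthermore,
\begin{equation}\label{eq:zero}
\int_{\partial K}F_u\,\ip{\nu}{u}\,\dif\HH=0.
\end{equation}
\end{lem}

\begin{proof}
Up to a null set, $\partial K$ consists of an upper and a lower graph over the interior of the projection of $K$ onto $u^\perp$. On each graph, $|\ip{\nu}{u}|\,\dif\HH$ projects to Lebesgue measure. The map $\iota_u$ exchanges the graphs, commutes with the projection and preserves $F_u$. Finally, $\ip{\nu}{u}$ has opposite signs on the two graphs.
\end{proof}

For $v=(v_1,\dots,v_m)\in(\R^n)^m$ and $s\in\R^m$, we write $v+s\otimes u$ for $(v_i+s_iu)_{i=1}^m$. Maps of $\R^n$ or $K$ act on tuples componentwise.

\begin{dfn}\label{def:W}
A locally Lipschitz function $W:(\R^n)^m\to[0,\infty)$, not identically zero, is \emph{shadow-convex} if
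\begin{enumerate}
\item[(W1)] $s\mapsto W(v+s\otimes u)$ is convex on $\R^m$ for all $v$ and $u$;
\item[(W2)] $W(gv)=W(v)$ for all $g\in\mathrm O(n)$;
\item[(W3)] $W$ is positively homogeneous of some degree $q>0$.
\end{enumerate}
We set $M_W(K):=\max_{v\in K^m}W(v)$ and $\mathcal Q_W(K):=M_W(K)/\vol_n(K)^{q/n}$.
\end{dfn}

The intrinsic volumes of $\conv\{x_i+t\beta_iu\}_i$ are convex functions of $t$, for any points $x_i$ and real numbers $\beta_i$ \cite{RS,Shephard}. Hence the functions maximized in Theorems~\ref{thm:main} and~\ref{thm:var} are shadow-convex. In general, $M_W$ is continuous, and it is positive on $\mathcal K_o^n$. By (W1), $W$ is convex in each $v_i$, so the maximum is attained at a tuple of extreme points.

The next lemma is Macbeath's argument.

\begin{lem}\label{lem:Mac}
If $W$ is shadow-convex, then $\mathcal Q_W(K)\geq\mathcal Q_W(B_2^n)$ for every convex body $K$.
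\end{lem}

\begin{proof}
The function $M_W(K_t)=\max_{v\in K^m}W(v(t))$ is convex in $t$ by (W1) and even by (W2). Thus $M_W(K_0)\leq M_W(K)$. A suitable sequence of iterated Steiner symmetrals of $K$ converges to a centered ball.
\end{proof}

\subsection{Generalized gradients}
The volume of a convex hull is not everywhere differentiable in the points, so we use Clarke's derivative
\[
W^\circ(v;a):=\limsup_{v'\to v,\ \varepsilon\downarrow0}\frac{W(v'+\varepsilon a)-W(v')}{\varepsilon}.
\]
For locally Lipschitz $W$, the function $W^\circ(v;\cdot)$ is the support function of a nonempty compact convex set $\partial W(v)\subset(\R^n)^m$. The map $v\mapsto\partial W(v)$ is locally bounded and has closed graph \cite[Section~2.1]{Clarke}.

\begin{lem}\label{lem:grad}
Let $W$ be shadow-convex, $v\in(\R^n)^m$ and $u\in\sph$.
\begin{enumerate}
\item[(i)] If $\xi\in\partial W(v)$, then $W(v+s\otimes u)\geq W(v)+\sum_is_i\ip{\xi_i}{u}$ for all $s\in\R^m$.
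\item[(ii)] If $c\in\R^m$ satisfies $W(v+s\otimes u)\geq W(v)+\ip cs$ for all $s\in\R^m$, then some $\xi\in\partial W(v)$ has $\ip{\xi_i}{u}=c_i$ for all $i$.
\item[(iii)] If $\xi\in\partial W(v)$, then $\sum_i\ip{\xi_i}{v_i}=qW(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $a=s\otimes u$ and $\varepsilon\leq1$, convexity bounds the difference quotient by $W(v'+a)-W(v')$. Hence $W^\circ(v;a)\leq W(v+a)-W(v)$, which gives (i).

In (ii), the linear functional $s\otimes u\mapsto\ip cs$ is dominated on its domain by the sublinear function $W^\circ(v;\cdot)$. The Hahn--Banach theorem extends it to an element of $\partial W(v)$.

Finally, $W(v'\pm\varepsilon v)=(1\pm\varepsilon)^qW(v')+O(\varepsilon|v-v'|)$. So $W^\circ(v;\pm v)=\pm qW(v)$, and (iii) follows.
\end{proof}

\section{The First Variation and Balancing Measures}\label{sec:bal}

In this section we express the Euler--Lagrange condition for $\mathcal Q_W$ as the existence of a measure. Here and in the next two sections, $W$ is shadow-convex, $K\in\mathcal K_o^n$, and $M:=M_W(K)$. No smoothness or strict convexity of $K$ is assumed.

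The maximal configurations, together with their gradients, form the nonempty compact set
\[
\MM:=\{(v,\xi):v\in(\partial K)^m,\ W(v)=M,\ \xi\in\partial W(v)\}.
\]
Let $(v,\xi)\in\MM$ and $x\in K$. Moving only $v_i$ to $x$ and applying Lemma~\ref{lem:grad}(i), we get $\ip{\xi_i}{x-v_i}\leq0$. Thus $\xi_i$ is either zero or an outer normal of $K$ at $v_i$. In particular,
\begin{equation}\label{eq:normal}
\ip{\xi_i}{v_i}>0\ \text{ if }\xi_i\neq0,\qquad \xi_i=|\xi_i|\,\nu(v_i)\ \text{ if $v_i$ is regular}.
\end{equation}

\begin{dfn}
A finite Borel measure $\mu$ on $\MM$ is a \emph{balancing measure} if
\begin{equation}\label{eq:bal}
\int_{\MM}\sum_{i=1}^m\varphi(v_i)|\xi_i|\,\dif\mu=\int_{\partial K}\varphi\,\dif\HH
\end{equation}
for every nonnegative Borel function $\varphi$ on $\partial K$. We call $K$ \emph{stationary} if it has a balancing measure.
\end{dfn}

If $Z\subset\partial K$ is null, then \eqref{eq:bal} shows that, $\mu$-almost everywhere, no $v_i$ with $\xi_i\neq0$ lies in $Z$. We use this without further comment. Taking $\varphi(x)=\ip{x}{\nu(x)}$ and using \eqref{eq:vol} and Lemma~\ref{lem:grad}(iii), we also obtain
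\begin{equation}\label{eq:mass}
qM\,\mu(\MM)=n\vol_n(K).
\end{equation}

\begin{pro}\label{pro:bal}
If $K$ is a local minimizer of $\mathcal Q_W$, then $K$ is stationary. The same holds if $K=-K$ and $K$ is a local minimizer among origin-symmetric convex bodies.
\end{pro}

\begin{proof}
Let $\varphi\in C(\partial K)$. For small $\varepsilon>0$, put
\[
K^\varepsilon:=\conv\{(1+\varepsilon\varphi(x))x:x\in\partial K\}.
\]
Then $K^\varepsilon\to K$ as $\varepsilon\to0$. Since $K^\varepsilon$ contains the star body bounded by these points,
\[
\vol_n(K^\varepsilon)\geq\frac1n\int_{\partial K}(1+\varepsilon\varphi)^n\ip x\nu\,\dif\HH .
\]
With $\gamma:=qM/(n\vol_n(K))$, local minimality gives
\begin{equation}\label{eq:lower}
M_W(K^\varepsilon)\geq M+\varepsilon\gamma\int_{\partial K}\varphi\,\ip x\nu\,\dif\HH+O(\varepsilon^2).
\end{equation}

The maximum $M_W(K^\varepsilon)$ is attained at extreme points. Hence it equals $W(v^\varepsilon+\varepsilon a^\varepsilon)$ for some $v^\varepsilon\in(\partial K)^m$, where $a_i^\varepsilon=\varphi(v_i^\varepsilon)v_i^\varepsilon$. Along a subsequence, $v^\varepsilon\to v$ and $a^\varepsilon\to a$, and $W(v)=M$ by continuity. Since $W(v^\varepsilon)\leq M$ and $W$ is locally Lipschitz, \eqref{eq:lower} implies
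\begin{equation}\label{eq:sep}
\gamma\int_{\partial K}\varphi\,\ip x\nu\,\dif\HH\leq W^\circ(v;a)\leq\max_{(v,\xi)\in\MM}\sum_i\varphi(v_i)\ip{\xi_i}{v_i}.
\end{equation}

The measures $\int_\MM\sum_i\ip{\xi_i}{v_i}\delta_{v_i}\,\dif\mu_0$, with $\mu_0$ a probability measure on $\MM$, form a convex and weak$^*$ compact set. By \eqref{eq:sep}, no continuous function separates $\gamma\ip x\nu\,\dif\HH$ from this set. So for some $\mu_0$,
\begin{equation}\label{eq:cone}
\int_\MM\sum_i\varphi(v_i)\ip{\xi_i}{v_i}\,\dif\mu_0=\gamma\int_{\partial K}\varphi\,\ip x\nu\,\dif\HH
\end{equation}
for all continuous $\varphi$, and hence for all nonnegative Borel $\varphi$. By \eqref{eq:normal} and \eqref{eq:cone}, $\mu_0$-almost everywhere each $v_i$ with $\xi_i\neq0$ is regular, and then $\ip{\xi_i}{v_i}=|\xi_i|\ip{v_i}{\nu(v_i)}$. Replacing $\varphi$ by $\varphi/\ip x\nu$ shows that $\mu_0/\gamma$ is a balancing measure.

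In the symmetric case, the same argument gives \eqref{eq:cone} for even $\varphi$. By (W2), the map $(v,\xi)\mapsto(-v,-\xi)$ preserves $\MM$. After averaging $\mu_0$ with its image under this map, both sides of \eqref{eq:cone} vanish for odd $\varphi$, and we conclude as before.
\end{proof}

\section{From Stationarity to Constancy}\label{sec:const}

A balancing measure provides the average that the definition of $M_W$ lacks. We now apply the convexity argument of \cite{LinXing} to this average.

\begin{pro}\label{pro:const}
Let $\mu$ be a balancing measure and let $u$ be generic. Then for $\mu$-almost every $(v,\xi)$,
\[
\sum_iF_u(v_i)\ip{\xi_i}{u}=0\qquad\text{and}\qquad W(v(t))=M\quad\text{for }-1\leq t\leq1.
\]
\end{pro}

\begin{proof}
Denote the sum by $S(v,\xi)$. The function $t\mapsto W(v(t))$ is convex, and Lemma~\ref{lem:grad}(i) gives
\begin{equation}\label{eq:tan}
W(v(t))\geq M+(t-1)S(v,\xi).
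\end{equation}
At the endpoints, $W(v(1))=M$ and $W(v(-1))=W(\iota_uv)\leq M$. Taking $t=-1$ in \eqref{eq:tan}, we see that $S\geq0$ on $\MM$. On the other hand, \eqref{eq:normal}, \eqref{eq:bal} and \eqref{eq:zero} give
\[
\int_\MM S\,\dif\mu=\int_{\partial K}F_u\ip\nu u\,\dif\HH=0.
\]
Thus $S=0$ almost everywhere. At such a point, $W(v(t))\geq M$ by \eqref{eq:tan}, and $W(v(t))\leq M$ on $[-1,1]$ by convexity.
\end{proof}

In particular, $\iota_uv$ is again a maximal configuration. To iterate this observation, we must also transport the gradients. For almost every $x\in\partial K$, set
\[
J_u(x):=\frac{|\ip{\nu(x)}{u}|}{|\ip{\nu(\iota_ux)}{u}|}\in(0,\infty).
\]

\begin{pro}\label{pro:trans}
Let $\mu$ be a balancing measure and let $u$ be generic. For $\mu$-almost every $(v,\xi)$, define
\[
\eta_i:=J_u(v_i)\,|\xi_i|\,\nu(\iota_uv_i)\ \text{ if }\xi_i\neq0,\qquad\eta_i:=0\ \text{ if }\xi_i=0.
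\]
Then $(\iota_uv,\eta)\in\MM$ almost everywhere, and the image of $\mu$ under $(v,\xi)\mapsto(\iota_uv,\eta)$ is a balancing measure.
\end{pro}

\begin{proof}
By \eqref{eq:bal} and Lemma~\ref{lem:iota}, every nonnegative Borel function $\varphi$ satisfies
\begin{equation}\label{eq:push}
\int_\MM\sum_i\varphi(\iota_uv_i)|\eta_i|\,\dif\mu=\int_{\partial K}(\varphi\circ\iota_u)\,J_u\,\dif\HH=\int_{\partial K}\varphi\,\dif\HH.
\end{equation}
It remains to prove that $\eta\in\partial W(\iota_uv)$ almost everywhere.

Take $(v,\xi)$ as in Proposition~\ref{pro:const} and put $c_i=\ip{\xi_i}{u}$. For $s\in\R^m$, (W2) and Lemma~\ref{lem:grad}(i) yield
\begin{align*}
W(\iota_uv+s\otimes u)&=W(v(-1)-s\otimes u)\\
&\geq M-\sum_i\bigl(2F_u(v_i)+s_i\bigr)c_i=W(\iota_uv)-\ip cs .
\end{align*}
By Lemma~\ref{lem:grad}(ii), there is $\xi'\in\partial W(\iota_uv)$ with $\ip{\xi_i'}{u}=-c_i$ for all $i$. Then $(\iota_uv,\xi')\in\MM$. Outside a $\mu$-null set, whenever $\xi_i\neq0$, both $v_i$ and $\iota_uv_i$ are regular and their normals are not orthogonal to $u$. For these indices, \eqref{eq:normal} forces $\xi_i'=\eta_i$. Using \eqref{eq:normal} for the remaining indices, we get
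\[
\sum_i\ip{\eta_i}{\iota_uv_i}\leq\sum_i\ip{\xi_i'}{\iota_uv_i}=qM,
\]
with equality only if $\xi'=\eta$. By \eqref{eq:push} with $\varphi=\ip x\nu$ and by \eqref{eq:mass}, the left-hand side has integral $n\vol_n(K)=qM\mu(\MM)$. Hence equality holds almost everywhere.
\end{proof}

\section{Rigidity of Stationary Bodies}\label{sec:rig}

Many maximal configurations may share a vertex and have gradients of different lengths there. We select the largest length at each point. Because the class of all balancing measures is invariant under chord reversal, this selection is invariant as well.

\subsection{An invariant normal field}

\begin{lem}\label{lem:field}
If $K$ is stationary, then there is a bounded Borel function $\lambda$ on $\partial K$, positive almost everywhere, such that $N:=\lambda\nu$ satisfies
\begin{equation}\label{eq:Joa}
\ip{N(x)}{x-y}=\ip{N(y)}{y-x}\qquad\text{for almost every }(x,y)\in\partial K\times\partial K.
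\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal L$ be the class of Borel functions $\ell:\partial K\to[0,\infty]$ with the following property: for every balancing measure $\mu$, we have $|\xi_i|\leq\ell(v_i)$ for all $i$, $\mu$-almost everywhere. This class contains a finite constant, since $\MM$ is compact. It is also closed under countable infima. Hence it contains a bounded function $\lambda$ of least integral, and $\lambda\leq\ell$ almost everywhere for each $\ell\in\mathcal L$. Applying \eqref{eq:bal} to the indicator function of $\{\lambda=0\}$ shows that this set is null.

Let $u$ be generic and let $\mu$ be any balancing measure. The measure constructed from $\mu$ in Proposition~\ref{pro:trans} is balancing. Therefore $J_u(v_i)|\xi_i|\leq\lambda(\iota_uv_i)$ whenever $\xi_i\neq0$, $\mu$-almost everywhere. This says that $(\lambda\circ\iota_u)/J_u\in\mathcal L$, so
\[
\lambda(x)\,|\ip{\nu(x)}{u}|\leq\lambda(\iota_ux)\,|\ip{\nu(\iota_ux)}{u}|\qquad\text{for almost every }x.
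\]
Since $\iota_u$ is an involution preserving null sets, equality holds almost everywhere. Multiplying by $|x-\iota_ux|$ gives the identity in \eqref{eq:Joa} for $y=\iota_ux$.

By Fubini's theorem, almost every $x$ is regular and satisfies this identity for almost every $u$. Fix such an $x$, with tangent hyperplane $H_x$. The map $u\mapsto\iota_ux$ from the open hemisphere $\{\ip{\nu(x)}{u}<0\}$ onto $\partial K\setminus H_x$ is given by the radial function of $K-x$, so it is locally Lipschitz. Hence the identity holds for almost every $y\in\partial K\setminus H_x$. The set $\partial K\cap H_x$ is either null or a facet. In the second case, both sides vanish on its relative interior.
\end{proof}

\begin{thm}\label{thm:rig}
Let $n\geq2$ and let $W$ be shadow-convex. Every stationary body $K\in\mathcal K_o^n$ is an ellipsoid.
\end{thm}

\begin{proof}
Put $b(x,y):=\ip{N(x)}{x-y}$, which is affine in $y\in\R^n$. A subset of $\partial K$ of full measure is not contained in a hyperplane. So by \eqref{eq:Joa} we may choose affinely independent points $y_0,\dots,y_n\in\partial K$ such that $b(x,y_k)=b(y_k,x)$ for all $k$ and almost every $x$. Let $\beta_0,\dots,\beta_n$ be the associated barycentric coordinates, and define
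\[
B(x,y):=\sum_{k=0}^n\beta_k(y)\,b(y_k,x),\qquad x,y\in\R^n.
\]
The function $B$ is affine in each variable, and $B(x,\cdot)=b(x,\cdot)$ for almost every $x\in\partial K$. Thus the polynomial $p(x):=B(x,x)$, of degree at most two, vanishes almost everywhere on $\partial K$. By continuity it vanishes on all of $\partial K$.

Let $z$ be the barycenter of surface measure on $\partial K$, which is an interior point of $K$. Then
\[
p(z)=\frac1{\HH(\partial K)}\int_{\partial K}b(x,z)\,\dif\HH(x)>0.
\]
On each line through $z$, the polynomial $p$ is positive at $z$ and vanishes at the two boundary points of $K$. It is therefore strictly concave on that line, and nonnegative exactly on the chord. Hence the quadratic part of $p$ is negative definite and $K=\{p\geq0\}$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:var}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Affine invariance gives (iii)$\Rightarrow$(i), and \eqref{eq:Mac} gives (i)$\Rightarrow$(ii). For (ii)$\Rightarrow$(iii), translate $K$ into $\mathcal K_o^n$. Then apply Proposition~\ref{pro:bal} and Theorem~\ref{thm:rig} to $W(v)=\vol_n(\conv\{v_1,\dots,v_m\})$.
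\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
In (b), centered ellipsoids are minimizers by Lemma~\ref{lem:Mac} and linear invariance. The converse follows from the symmetric case of Proposition~\ref{pro:bal} and Theorem~\ref{thm:rig}.

In (a), balls are minimizers by Lemma~\ref{lem:Mac} and translation invariance. By Proposition~\ref{pro:bal} and Theorem~\ref{thm:rig}, a local minimizer is, after a translation, a stationary ellipsoid $K=\{x:\ip{Sx}{x}\leq1\}$ with $S$ symmetric. Suppose that $S$ is not a multiple of the identity. For unit vectors $u$ we have $F_u(x)=\ip{b_u}{x}$, where
\[
b_u=u-\frac{Su}{\ip{Su}{u}}\in u^\perp .
\]
So $x(t)=T_tx$, where $T_tx:=x+(t-1)\ip{b_u}{x}u$ has determinant one for all real $t$.

By Proposition~\ref{pro:const} and Fubini's theorem, there is a polytope $P$ with $V_j(P)>0$ such that, for almost every $u$, the function $t\mapsto V_j(T_tP)$ is constant on $[-1,1]$. This function is real-analytic on $\R$. Indeed, it is the sum over the $j$-faces $F$ of $P$ of $\vol_j(T_tF)$ times the Gaussian measure of the normal cone of $T_tP$ at $T_tF$. That cone is the image of a fixed cone under the inverse transpose of $T_t$. Hence the function is constant on $\R$.

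Choose a $j$-simplex $\Delta\subset P$, with direction space $E$, and a vector $e\in E\setminus\{o\}$. The condition $\ip{b_u}{e}=0$ reads $\ip{Se}{u}|u|^2=\ip eu\ip{Su}{u}$. If this were an identity in $u$, then $\ip eu$ would divide $\ip{Se}{u}$, and $S$ would be scalar. Thus almost every $u$ satisfies both $\ip{b_u}{e}\neq0$ and $u\notin E$. For such $u$, choose a basis $e_1,\dots,e_j$ of $E$ with $\ip{b_u}{e_1}=1$ and $\ip{b_u}{e_k}=0$ for $k>1$. Then $\vol_j(T_t\Delta)$ is a positive multiple of
\[
|(e_1+(t-1)u)\wedge e_2\wedge\dots\wedge e_j|,
\]
which is unbounded in $t$. This contradicts $V_j(T_tP)\geq\vol_j(T_t\Delta)$.
\end{proof}

\section{Stability of Macbeath's Inequality}\label{sec:stab}

By Theorem~\ref{thm:main}, stability is a question about bodies near the ball. We test such bodies with deformed and rotated copies of a maximal polytope of the ball. No explicit description of that polytope is needed. In this section, $\sigma$ is the uniform probability measure on $\sph$, norms and unmarked integrals refer to $\sigma$, and $\dif g$ is Haar probability measure on $\mathrm O(n)$.

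\subsection{Averaging over rotations}
Fix a polytope $P\subset B_2^n$ of volume $M_m(B_2^n)$ whose vertices $p_1,\dots,p_l$, $l\leq m$, lie on $\sph$. Triangulate $\partial P$ without new vertices, orient the simplices $\tau$ outward, and put
\[
\Phi(v):=\frac1{n!}\sum_\tau\det(v_{\tau_1},\dots,v_{\tau_n}),\qquad v\in(\R^n)^l.
\]
The polynomial $\Phi$ is translation invariant and affine in each $v_i$, and $\Phi(p)=\vol_n(P)$. Moreover,
\begin{equation}\label{eq:Phi}
\Phi(v)\leq\vol_n(\conv\{v_1,\dots,v_l\})\qquad\text{for $v$ near $p$}.
\end{equation}
To see this, cone the perturbed simplices from a fixed interior point of $P$. The cones remain positively oriented and lie in the convex hull. They do not overlap, because the radial projection of the perturbed surface has degree one.

Hence $p$ is a local maximum of $\Phi$ on $(B_2^n)^l$, and $\nabla_i\Phi(p)=\lambda_ip_i$ with $\lambda_i\geq0$. Homogeneity and translation invariance give
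\[
\sum_i\lambda_i=n\vol_n(P),\qquad\sum_i\lambda_ip_i=o.
\]
In particular $o\in P$, so every determinant in $\Phi(p)$ is nonnegative. For $i\neq j$, the mixed Hessian $D_{ij}:=\nabla_i\nabla_j\Phi(p)$ is an antisymmetric matrix. The numbers
\[
\omega_{ij}:=\frac{\ip{p_i}{D_{ij}p_j}}{n(n-1)\vol_n(P)}=\frac{\sum_{\tau\ni i,j}\det(p_{\tau_1},\dots,p_{\tau_n})}{n(n-1)\,n!\vol_n(P)}
\]
are nonnegative and sum to one. If $\omega_{ij}>0$, then the angle $\theta_{ij}$ between $p_i$ and $p_j$ lies in $(0,\pi)$.

For a continuous map $X:\sph\to\R^n$ with $\|X\|_\infty\leq1$, write $X_i^g:=g^{-1}X(gp_i)$ and
\[
\mathcal F(X):=\frac1{\vol_n(P)}\int\Phi\bigl((p_i+X_i^g)_i\bigr)\,\dif g.
\]
Expanding $\Phi$ at $p$ gives
\begin{equation}\label{eq:exp}
\mathcal F(X)=1+n\int\ip{X(w)}{w}\,\dif\sigma(w)+Q(X)+O(\|X\|_\infty\|X\|_2^2),
\end{equation}
where
\[
Q(X):=\frac1{2\vol_n(P)}\sum_{i\neq j}\int\ip{X_i^g}{D_{ij}X_j^g}\,\dif g
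\]
is a continuous quadratic form on $L^2$. By \eqref{eq:Phi}, if $\|X\|_\infty$ is small and $w+X(w)\in K$ for all $w$, then
\begin{equation}\label{eq:test}
\mathcal F(X)\leq M_m(K)/\vol_n(P).
\end{equation}

For $\psi\in L^2(\sph)$ and a smooth tangent field $Y$, define
\[
G(\psi,Y):=Q(\psi w+Y)-\frac{n(n-1)}2\|\psi\|_2^2-n\int\psi\dv Y-\frac n2\|Y\|_2^2.
\]

\begin{lem}\label{lem:pos}
If $\psi\neq0$ is orthogonal to the spherical harmonics of degree at most two, then $G(\psi,Y)>0$ for some smooth tangent field $Y$.
\end{lem}

\begin{proof}
First let $\psi=\sum_k\psi_k$ be a finite sum of spherical harmonics, with $\psi_k$ of degree $k$. Let $Y=\sum_kt_k\nabla\psi_k$ with real $t_k$, and put $X=\psi w+Y$.

Fix $i\neq j$. By invariance of Haar measure, the matrix $\int X_i^g\otimes X_j^g\,\dif g$ commutes with all orthogonal maps fixing $p_i$ and $p_j$. So its antisymmetric part is supported on the span of these two vectors, and the pair contributes nothing to $Q(X)$ if $p_i=-p_j$. Otherwise, put $\theta=\theta_{ij}$. Let $\gamma$ be the unit-speed great circle with $\gamma(0)=p_i$ and $\gamma(\theta)=p_j$, and set
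\[
a(s):=\psi(g\gamma(s)),\qquad y(s):=\ip{Y(g\gamma(s))}{g\gamma'(s)}.
\]
Only the components of $X_i^g$ and $X_j^g$ in the plane of $\gamma$ matter. Computing their determinant, we find that the pair contributes
\[
\frac{n(n-1)}2\,\omega_{ij}\int\Bigl(a(0)a(\theta)+y(0)y(\theta)+\bigl(a(0)y(\theta)-y(0)a(\theta)\bigr)\cot\theta\Bigr)\dif g .
\]

Let $L_k$ be the Legendre polynomial of dimension $n$ and degree $k$, with $L_k(1)=1$, and let $C_k(\theta):=L_k(\cos\theta)$. By the Funk--Hecke formula \cite{Groemer96},
\[
\int\psi_k(g\gamma(s))\,\psi_{k'}(g\gamma(s'))\,\dif g=\delta_{kk'}\|\psi_k\|_2^2\,C_k(s'-s).
\]
Differentiating in $s$ and $s'$ shows that the integral in the contribution of the pair equals $\sum_kq_k(\theta)\|\psi_k\|_2^2$, where
\[
q_k(\theta):=C_k(\theta)-t_k^2C_k''(\theta)+2t_kC_k'(\theta)\cot\theta .
\]
With $\Lambda_k:=L_k'(1)=k(k+n-2)/(n-1)$, we have $q_k(0^+)=1+t_k^2\Lambda_k-2t_k\Lambda_k$. Since $\|\nabla\psi_k\|_2^2=(n-1)\Lambda_k\|\psi_k\|_2^2$, the other three terms of $G$ add up to $-\frac{n(n-1)}2\sum_kq_k(0^+)\|\psi_k\|_2^2$. Therefore
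\begin{equation}\label{eq:diag}
G(\psi,Y)=\frac{n(n-1)}2\sum_k\|\psi_k\|_2^2\sum_{\omega_{ij}>0}\omega_{ij}\bigl(q_k(\theta_{ij})-q_k(0^+)\bigr).
\end{equation}

If $t_k=0$, the inner sum is at least $-2$. Now let $k\geq3$ and $t_k=1/k$. We use the standard identities \cite[Section~4.7]{Szego}
\begin{gather*}
C_k''+(n-2)C_k'\cot\theta+k(k+n-2)C_k=0,\\
xL_k'(x)-kL_k(x)=\frac{k}{k+n-3}L_{k-1}'(x).
\end{gather*}
They give
\[
q_k(\theta)=-\frac{2k+n-2}{k(k+n-3)}\,L_{k-1}'(\cos\theta).
\]
The polynomial $L_{k-1}'$ is a positive multiple of the Legendre polynomial of dimension $n+2$ and degree $k-2\geq1$. Hence $L_{k-1}'(\cos\theta)<L_{k-1}'(1)$ for $0<\theta<\pi$, and the inner sum in \eqref{eq:diag} is strictly positive.

For general $\psi$, take $t_k=1/k$ for $3\leq k\leq k_0$ and $t_k=0$ otherwise. Formula \eqref{eq:diag} remains valid by $L^2$-continuity. For large $k_0$, the positive terms outweigh the tail.
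\end{proof}

\subsection{Proof of Theorem~\ref{thm:stab}}
Define $\varepsilon(K)\geq0$ by
\[
M_m(K)=(1+\varepsilon(K))\,\alpha_{n,m}\vol_n(K).
\]
If the theorem fails, there is a sequence of bodies with $A(K)>0$ and $\varepsilon(K)=o(A(K)^2)$. We omit the index and write $\varepsilon=\varepsilon(K)$. All limits below are taken along this sequence.

After an affine map, $K$ has the volume of $B_2^n$, centroid $o$, and a scalar covariance matrix. Such bodies form a compact family, and $\varepsilon\to0$. So Theorem~\ref{thm:main} implies $K\to B_2^n$. Write the radial function of $K$ as $1+\varphi$, and put $\delta:=\|\varphi\|_2$. Then $\|\varphi\|_\infty\to0$ and $A(K)=O(\delta)$, so that $\varepsilon=o(\delta^2)$.

The normalization says that $\int(1+\varphi)^n=1$ and that $\int(1+\varphi)^{n+k}H=0$ for every spherical harmonic $H$ of degree $k\in\{1,2\}$. Consequently,
\begin{equation}\label{eq:low}
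\int\varphi=-\frac{n-1}2\delta^2+o(\delta^2),\qquad\int\varphi H=O(\delta^2).
\end{equation}

\smallskip
\noindent\emph{Step 1: compactness of $\varphi/\delta$ in $L^2$.}
We may assume $\lambda_1>0$. With $\theta$ denoting spherical distance, let
\[
\varphi^t(w):=\max_{w'\in\sph}\Bigl(\varphi(w')-\frac{\theta(w,w')^2}{2t}\Bigr),\qquad t>0.
\]
For $g\in\mathrm O(n)$, put $w_i=gp_i$, $x_i=(1+\varphi(w_i))w_i$ and $s=\sum_i|\varphi(w_i)|$. Let $w'$ attain the maximum defining $\varphi^{1/8}(w_1)$. Put
\[
x'=(1+\varphi(w'))w',\qquad h=\varphi(w')-\varphi(w_1)\geq0,\qquad\theta=\theta(w_1,w').
\]
Then $\theta\to0$ uniformly in $g$, and
\[
\ip{w_1}{x'-x_1}\geq h-\theta^2,\qquad|x'-x_1|\leq h+2\theta.
\]
The function $x\mapsto\Phi(g^{-1}x)$ is affine in $x_1$, with gradient $\lambda_1w_1+O(s)$. Replacing $x_1$ by $x'$ therefore changes its value by at least
\[
\lambda_1(h-\theta^2)-Cs(h+2\theta)\geq\frac{\lambda_1}2(h-4\theta^2)-C's^2,
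\]
once $\|\varphi\|_\infty$ is small. Here $C$ and $C'$ depend only on $P$, and $h-4\theta^2=(\varphi^{1/8}-\varphi)(w_1)$. By \eqref{eq:Phi}, the new value is at most $(1+\varepsilon)\vol_n(P)$. By \eqref{eq:exp} and \eqref{eq:low}, the old value has average $(1+O(\delta^2))\vol_n(P)$. Averaging over $g$ gives
\[
\int(\varphi^{1/8}-\varphi)=O(\delta^2).
\]

Since $\varphi$ is Lipschitz, the Hopf--Lax semigroup is Lipschitz in $(t,w)$ and satisfies $\partial_t\varphi^t=\frac12|\nabla\varphi^t|^2$ almost everywhere \cite[Chapter~22]{Villani}. Hence $\|\nabla\varphi^t\|_2=O(\delta)$ for some $t\in(0,1/8)$ depending on $K$. Also $0\leq\varphi^t-\varphi\leq2\|\varphi\|_\infty$, so
\[
\|\varphi^t-\varphi\|_2^2\leq2\|\varphi\|_\infty\int(\varphi^{1/8}-\varphi)=o(\delta^2).
\]
By Rellich's theorem, $\varphi/\delta\to\psi$ in $L^2$ along a subsequence. We have $\|\psi\|_2=1$, and by \eqref{eq:low}, $\psi$ is orthogonal to the harmonics of degree at most two.

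\smallskip
\noindent\emph{Step 2: passage to the limit.}
Fix a smooth tangent field $Y$, and set
\[
\widetilde w:=\frac{w+\delta Y(w)}{|w+\delta Y(w)|},\qquad X(w):=(1+\varphi(\widetilde w))\widetilde w-w.
\]
For small $\delta$, the map $w\mapsto\widetilde w$ is a diffeomorphism, and it pushes $\sigma$ forward to $(1-\delta\dv Y+O(\delta^2))\sigma$. It follows that $\|X\|_\infty\to0$, that $X/\delta\to\psi w+Y$ in $L^2$, and that
\[
\int\ip{X(w)}{w}=\int\varphi-\delta^2\int\psi\dv Y-\frac{\delta^2}2\|Y\|_2^2+o(\delta^2).
\]
Together with \eqref{eq:exp} and \eqref{eq:low}, this yields
\[
\mathcal F(X)=1+\delta^2G(\psi,Y)+o(\delta^2).
\]
Since $w+X(w)\in\partial K$, inequality \eqref{eq:test} gives $\mathcal F(X)\leq1+\varepsilon=1+o(\delta^2)$. Thus $G(\psi,Y)\leq0$ for every $Y$, contradicting Lemma~\ref{lem:pos}. \qed

\begin{rem}\label{rem:sharp}
Let $n=2$, and let $k\geq3$ be an integer not divisible by $m$. For small $\delta>0$, let $K^\delta$ be the convex body with radial function $\rho(s)=1+\delta\cos ks$. To first order, ellipses near the disc involve only harmonics of degree at most two, so $A(K^\delta)\geq c\delta$.

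An inscribed $m$-gon with polar angles $s_i$ has area
\[
\frac12\sum_i\rho(s_i)\rho(s_{i+1})\sin(s_{i+1}-s_i).
\]
At $\delta=0$, this has a nondegenerate maximum, modulo rotations, at equally spaced angles, and its $\delta$-derivative vanishes there. If the angles are at a small distance $\eta$ from equal spacing, the area is therefore at most $M_m(B_2^2)-c\eta^2+C\delta\eta+C\delta^2$. Since $\vol_2(K^\delta)\geq\pi$, we get $\varepsilon(K^\delta)=O(\delta^2)$. So the exponent in Theorem~\ref{thm:stab} is optimal in the plane. We do not claim that it is optimal for every pair $(n,m)$.
\end{rem}

\end{document}
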